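\documentclass[12pt,reqno]{amsart}

\usepackage{geometry}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\E{\mathbb{E}}
\newcommand\Prob{\mathbb{P}}
\newcommand\Z{\mathbb{Z}}
\newcommand\N{\mathbb{N}}
\newcommand\A{\mathcal{A}}
\newcommand\B{\mathcal{B}}
\newcommand\CC{\mathcal{C}}
\newcommand\D{\mathcal{D}}
\newcommand\X{\mathcal{X}}
\newcommand\ep{\varepsilon}
\newcommand\ba{{\boldsymbol\alpha}}
\newcommand\bb{{\boldsymbol\beta}}
\newcommand\Aut{\operatorname{Aut}}
\newcommand\IP{\mathrm{IP}}

\begin{document}

\title[An IP Szemer\'edi theorem for arbitrary groups]{An IP Szemer\'edi theorem for arbitrary groups and applications}
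\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a multiple recurrence theorem for any number $d$ of commuting measure-preserving actions of an arbitrary group. Neither amenability nor countability is assumed. For a set of measure at least $\ep$, the times at which the multiple return has measure greater than $\delta$ form an $\IP^*_r$ set. Here $r$ and $\delta$ depend only on $d$ and $\ep$, and $\delta$ is explicit in terms of the hypergraph removal lemma. This extends the IP Szemer\'edi theorem of Furstenberg and Katznelson and the noncommutative Roth theorem of Bergelson and McCutcheon, and it answers questions of Austin and of Jamneshan and Pan. The applications include syndeticity that is uniform over all groups, a lower bound for multiple ergodic averages that is uniform over all amenable groups, and IP versions of the corners theorem and of topological multiple recurrence for amenable groups.
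\end{abstract}

\maketitle

\section{Introduction}

Furstenberg \cite{F77} showed that Szemer\'edi's theorem on arithmetic progressions \cite{Sz} is equivalent to a multiple recurrence property of measure-preserving transformations. Furstenberg and Katznelson extended this property to commuting transformations \cite{FK78}, and then to commuting IP systems \cite{FK85}. By their IP Szemer\'edi theorem, the multiple return times for commuting actions of an abelian group meet the set of finite sums of every sequence in the group. This is much stronger than syndeticity. In this paper we prove such a theorem for all groups.

For noncommutative groups the pattern has to be chosen with care, as the examples in \cite{BH,BL} show. Following Bergelson, McCutcheon and Zhang \cite{BMZ}, one takes commuting measure-preserving actions $T_1,\dots,T_d$ of a group $\Gamma$ and a set $E$ of positive measure, and studies
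\begin{equation}\label{eq:c}
c_E(\gamma):=\mu\big(E\wedge T_1^\gamma E\wedge T_1^\gamma T_2^\gamma E\wedge\dots\wedge T_1^\gamma\cdots T_d^\gamma E\big),\qquad\gamma\in\Gamma .
\end{equation}
For countable amenable $\Gamma$, the F\o lner averages of $c_E$ have a positive limit. This is proved in \cite{BMZ} for $d=2$ and by Austin \cite{A16} for all $d$. Zorin-Kranich \cite{ZK16} proved convergence without countability assumptions. Durcik, Greenfeld, Iseli, Jamneshan and Madrid \cite{DGIJM} proved positivity for $d=2$ and arbitrary amenable groups. They deduced that the return times are syndetic, uniformly over any uniformly amenable class of groups. Jamneshan and Pan \cite{JP} extended both results to all $d$, and asked whether the uniformity holds over all amenable groups, or even over all groups.

Much less is known without amenability. Bergelson and McCutcheon \cite{BM} proved that for $d=2$ and any countable group the return times form a central$^*$ set, and in particular a syndetic set. Sharper bounds for two actions of a minimally almost periodic group are due to Bergelson, Robertson and Zorin-Kranich \cite{BRZ}. Austin \cite[Section 1]{A16} asked whether the theorem of \cite{BM} extends to more actions, and \cite{JP} records this as open.

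As for IP recurrence, McCutcheon \cite{McC} proved a double recurrence theorem under a weakened commutativity hypothesis, and Zorin-Kranich \cite{ZK14} treated nilpotent groups. In their recent survey, Bergelson and Richter \cite[Section 6]{BR} single out the extension of the topological IP van der Waerden theorem to amenable groups as an open problem.

\subsection{Results}
As in \cite{DGIJM}, we let groups act on probability algebras. A \emph{probability algebra} $(X,\mu)$ is a $\sigma$-complete Boolean algebra with a strictly positive, countably additive probability measure. The measurable sets of any probability space, taken modulo null sets, form one. An \emph{action} of $\Gamma$ is a homomorphism $\gamma\mapsto T^\gamma$ into the group $\Aut(X,\mu)$ of measure-preserving automorphisms. Two actions $T,S$ \emph{commute} if $T^\gamma S^{\gamma'}=S^{\gamma'}T^\gamma$ for all $\gamma,\gamma'\in\Gamma$.

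Given $\gamma_1,\dots,\gamma_r\in\Gamma$ and a nonempty set $\alpha=\{t_1<\dots<t_k\}\subset\{1,\dots,r\}$, write $\gamma_\alpha=\gamma_{t_1}\cdots\gamma_{t_k}$. A set $R\subset\Gamma$ is $\IP_r^*$ if for all $\gamma_1,\dots,\gamma_r\in\Gamma$ some $\gamma_\alpha$ lies in $R$. Reversing the list shows that the order convention is immaterial, and that $R$ is $\IP_r^*$ if and only if $R^{-1}$ is. Every $\IP^*_r$ set is $\IP^*$, and hence central$^*$.

Let $\Delta_d(\eta)>0$ be the constant in the hypergraph removal lemma, which is stated as Theorem \ref{thm:removal}. Throughout the paper we put
\begin{equation}\label{eq:delta}
\delta=\delta(d,\ep):=\frac{\ep}{3}\,\Delta_d(\ep/2).
\end{equation}

\begin{theorem}[IP Szemer\'edi theorem for arbitrary groups]\label{thm:main}
For every $d\geq1$ and $0<\ep\leq 1$ there is $r=r(d,\ep)$ with the following property. Let $\Gamma$ be any group, let $T_1,\dots,T_d$ be commuting actions of $\Gamma$ on a probability algebra $(X,\mu)$, and let $E\in X$ satisfy $\mu(E)\geq\ep$. Then
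\[
\{\gamma\in\Gamma: c_E(\gamma)>\delta\}
\]
is an $\IP_r^*$ set.
\end{theorem}

To our knowledge, the $\IP^*$ property is new already for $d=2$, and for $d\geq3$ even syndeticity was not known for general groups. We deduce Theorem \ref{thm:main} from a statement that requires only part of the commutation relations.

\begin{theorem}\label{thm:partial}
For every $d\geq1$ and $0<\ep\leq1$ there is $r=r(d,\ep)$ with the following property. Let $U_m(t)\in\Aut(X,\mu)$, for $1\leq m\leq d$ and $1\leq t\leq r$, satisfy
\[
U_m(t)U_n(s)=U_n(s)U_m(t)\qquad\text{whenever } m<n\text{ and } s<t .
\]
Write $U_m(\alpha)=U_m(t_1)\cdots U_m(t_k)$ for $\alpha=\{t_1<\dots<t_k\}$. If $\mu(E)\geq\ep$, then for some nonempty $\alpha\subset\{1,\dots,r\}$,
\[
\mu\Big(\bigwedge_{l=0}^d U_1(\alpha)\cdots U_l(\alpha)E\Big)>\delta .
\]
\end{theorem}

Theorem \ref{thm:main} is the case $U_m(t)=T_m^{\gamma_t}$. When all the $U_m(t)$ commute, Theorem \ref{thm:partial} is a uniform version of the theorem of \cite{FK85} for invertible transformations.

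\begin{remark}
Our proof gives no explicit bound on $r$, and we do not claim that \eqref{eq:delta} is optimal. For $d\geq2$ one cannot replace $\delta$ by a fixed power of $\ep$, even when $\Gamma=\Z$; see \cite[Theorem 2.1]{BHK}. For $d=2$, Fox's bound \cite{Fox} allows $1/\delta$ to be a tower of twos of height $O(\log(2/\ep))$.
\end{remark}

\subsection*{Applications}
The first application concerns corners in dense sets. It contains the theorem on triangular patterns in \cite{DGIJM}, and it applies uniformly to all finite groups.

\begin{corollary}\label{cor:corners}
Let $\Gamma$ be an amenable group, let $\mathfrak m$ be a left-invariant mean on $\Gamma^d$, and let $\Lambda\subset\Gamma^d$ satisfy $\mathfrak m(1_\Lambda)\geq\ep$. For $\gamma\in\Gamma$ put
\[
\Lambda_\gamma=\{\theta\in\Gamma^d:(\gamma\theta_1,\dots,\gamma\theta_l,\theta_{l+1},\dots,\theta_d)\in\Lambda\text{ for all }0\leq l\leq d\}.
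\]
Then $\{\gamma:\mathfrak m(1_{\Lambda_\gamma})>\delta\}$ is $\IP^*_r$, where $r=r(d,\ep)$.
\end{corollary}

The second is an IP van der Waerden theorem for amenable groups.

\begin{corollary}\label{cor:top}
Let $T_1,\dots,T_d$ be commuting actions of an amenable group $\Gamma$ by homeomorphisms of a compact Hausdorff space, and suppose that the resulting action of $\Gamma^d$ is minimal. For every nonempty open set $V$ there is $r$ such that
\[
\{\gamma\in\Gamma: V\cap T_1^\gamma V\cap\dots\cap T_1^\gamma\cdots T_d^\gamma V\neq\emptyset\}
\]
is $\IP_r^*$.
\end{corollary}

Next, the hypothesis of uniform amenability can be removed from the uniform syndeticity theorems of \cite{DGIJM,JP}. This answers the question of Jamneshan and Pan.

\begin{corollary}\label{cor:synd}
In the setting of Theorem \ref{thm:main}, the group $\Gamma$ is covered by at most $2^{r-1}$ left translates of $\{\gamma:c_E(\gamma)>\delta\}$, and by at most $2^{r-1}$ right translates.
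\end{corollary}

Finally, positivity in the amenable ergodic Roth and Szemer\'edi theorems holds with an explicit bound that does not depend on the group.

\begin{corollary}\label{cor:folner}
In the setting of Theorem \ref{thm:main}, suppose that $\Gamma$ is amenable, and let $(\Phi_\iota)$ be a left F\o lner net. Then
\[
\liminf_\iota\frac1{|\Phi_\iota|}\sum_{\gamma\in\Phi_\iota}c_E(\gamma)\geq\delta .
\]
\end{corollary}

By \cite{ZK16}, this limit inferior is a limit and does not depend on the net.

\subsection{Proof methods}
We follow the general plan of Austin \cite{A10,A11,A16}. We pass to a sated extension, prove relative independence for its partially invariant $\sigma$-algebras, and finish with a removal lemma. The last step goes back to Tao \cite{T07}, and the coordinates that we use for it are those of Elek and Szegedy \cite{ES}. The use of Ramsey theory to obtain a stationary process comes from Furstenberg and Katznelson \cite{FK91}. Satedness was combined with minimal idempotent ultrafilters, for two actions, in \cite{BRZ}.

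The difficulty is to construct extensions at all. Without an invariant mean, the measures that arise are only asymptotically invariant, as is pointed out in \cite{BRZ}. We deal with this in two steps.

First, we replace $\Gamma^d$ by the group that has only the relations of Theorem \ref{thm:partial}. In this group a generator with last index $d$ has to commute only with the other generators at later times. We can therefore redefine these generators by extending partial automorphisms. This produces an invariant second copy of any function (Lemma \ref{lem:double}), in the spirit of Host's magic extensions \cite{Host}. The new action need not come from commuting actions, even when the original one does. This is why we prove the more general Theorem \ref{thm:partial}.

Second, we show that this single construction is enough. It gives the required independence for all sets of positions that contain the position $d-1$. The remaining cases then follow by induction on $d$.

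\subsection{Organization of the paper}
Section \ref{sec:systems} introduces stationary systems. In Section \ref{sec:proof} we prove Theorem \ref{thm:partial} and Corollaries \ref{cor:corners} and \ref{cor:top}. Corollaries \ref{cor:synd} and \ref{cor:folner} are proved in Section \ref{sec:uniform}. Appendix \ref{app:ext} collects facts about extensions of group actions, and Appendix \ref{app:removal} derives the form of the removal lemma that we need.

\subsection{Notation and conventions}
We write $\N=\{1,2,\dots\}$ and $[a,b]=\{a,a+1,\dots,b\}$. Functions are real-valued. Automorphisms act on functions by the rule $w1_E=1_{wE}$.

For a countable group $H$, an \emph{$H$-space} is a separable probability algebra with an action of $H$. We realize it on a standard probability space when convenient. An \emph{extension} of an $H$-space $X$ is an $H$-space that contains $X$ as an invariant $\sigma$-subalgebra. We write $\mu$ and $\int$ for the measure and the integral on whichever space is under discussion.

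\section{Stationary systems and sated enlargements}\label{sec:systems}

\subsection{A partially commutative group}
For $d\geq0$, let $G=G^{(d)}$ be the group with generators $g_m(t)$, where $m\in[1,d]$ and $t\in\Z$, and relations
\begin{equation}\label{eq:rel}
g_m(t)g_n(s)=g_n(s)g_m(t)\qquad(m<n,\ s<t).
\end{equation}
We call $t$ a \emph{time}, and we call the elements of $[0,d]$ \emph{positions}. A \emph{block} is a nonempty finite set of times. We write $\alpha<\beta$ if $\max\alpha<\min\beta$, and we identify $t$ with $\{t\}$. For a block $\alpha=\{t_1<\dots<t_k\}$ and positions $i\leq j$, put
\[
g_m(\alpha)=g_m(t_1)\cdots g_m(t_k),\qquad g_{ij}(\alpha)=g_{i+1}(\alpha)\cdots g_j(\alpha),\qquad \tau_j(\alpha)=g_{0j}(\alpha).
\]
The definitions and \eqref{eq:rel} give
\begin{equation}\label{eq:ip}
\tau_j(\alpha)=\tau_i(\alpha)g_{ij}(\alpha),\qquad g_{ij}(\alpha\cup\beta)=g_{ij}(\alpha)g_{ij}(\beta)\quad\text{if }\alpha<\beta .
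\end{equation}

For $S\subset[0,d]$ and $I\subset\Z$, let $G_S(I)$ be the subgroup generated by the $g_{ij}(t)$ with $i<j$ in $S$ and $t\in I$. We omit $S$ if $S=[0,d]$, and we omit $I$ if $I=\Z$. Sending any set of generators to $1$ defines a retraction of $G$. Hence the subgroup generated by a set of the $g_m(t)$ is presented by the relations \eqref{eq:rel} among them.

We use two kinds of homomorphism. First, let $J\subset\Z$ be finite, and let $\ba=(\alpha_t)_{t\in J}$ be an \emph{increasing} family of blocks, meaning that $\alpha_s<\alpha_t$ for $s<t$. Then $g_m(t)\mapsto g_m(\alpha_t)$ defines a homomorphism
\[
\sigma_\ba:G(J)\to G .
\]
It sends $g_{ij}(\beta)$ to $g_{ij}(\bigcup_{t\in\beta}\alpha_t)$, and therefore maps $G_S(J)$ into $G_S$.

Second, for $S=\{s_0<\dots<s_k\}$, the assignment $g_m(t)\mapsto g_{s_{m-1}s_m}(t)$ defines an isomorphism
\begin{equation}\label{eq:iso}
G^{(k)}\cong G_S .
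\end{equation}
Indeed, it respects the relations, and it has a left inverse that sends $g_{s_m}(t)$ to $g_m(t)$ for $m\in[1,k]$ and sends all other generators to $1$. By \eqref{eq:ip}, this isomorphism sends $g_{ij}(\alpha)$ to $g_{s_is_j}(\alpha)$, so it intertwines the maps $\sigma_\ba$.

\subsection{Stationary systems}

\begin{definition}
A \emph{$d$-system}, or simply a \emph{system}, is a pair $(X,\A)$, where $X$ is a $G$-space and $\A\subset X$ is a $\sigma$-subalgebra with the following \emph{stationarity} property. For all finite $J\subset\Z$, all increasing families $\ba=(\alpha_t)_{t\in J}$, all $w_1,\dots,w_n\in G(J)$ and all $f_1,\dots,f_n\in L^\infty(\A)$,
\[
\int\prod_{i=1}^n\sigma_\ba(w_i)f_i=\int\prod_{i=1}^n w_if_i .
\]
A system $(Y,\B)$ is an \emph{enlargement} of $(X,\A)$ if $\A$ is embedded in $\B$ in such a way that all integrals $\int\prod_i w_if_i$, with $w_i\in G$ and $f_i\in L^\infty(\A)$, agree in $X$ and in $Y$.
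\end{definition}

The algebra $\A$ is not assumed to be $G$-invariant. Stationarity says that an integral of a product of translates is unchanged when the times in it are replaced by blocks in the same order.

For nonempty $e\subset[0,d]$, let $\A_e$ consist of the $G_e$-invariant elements of $\A$, and put
\[
\CC_e(\A)=\bigvee_{k\in[0,d]\setminus e}\A_{e\cup\{k\}}\subset\A_e .
\]
Thus $\A_{\{l\}}=\A$, and $\CC_{[0,d]}(\A)$ is trivial. By \eqref{eq:ip},
\begin{equation}\label{eq:meet}
\A_e\cap\A_{e'}=\A_{e\cup e'}\qquad\text{if }e\cap e'\neq\emptyset .
\end{equation}
If $(Y,\B)$ enlarges $(X,\A)$, then $\A_e\subset\B_e$. For $f\in L^\infty(\A)$ we write
\[
f^{[l]}:=\tau_l(1)f .
\]
If $f\in L^\infty(\A_e)$, then $f^{[l]}$ is the same for all $l\in e$, and we denote it by $f^{[e]}$.

Fix an ultrafilter $p$ on the set of blocks contained in $\N$ such that $\{\alpha:\min\alpha>n\}\in p$ for every $n$, and such that
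\begin{equation}\label{eq:idem}
\lim_{\alpha\to p}\lim_{\beta\to p}\varphi(\alpha\cup\beta)=\lim_{\alpha\to p}\varphi(\alpha)
\end{equation}
for every bounded function $\varphi$. The ultrafilters with the first property form a compact right topological semigroup under the operation induced by union, so $p$ exists by Ellis's theorem \cite[Theorem 2.5]{HS}.

\begin{lemma}[Stationarization]\label{lem:stat}
Let $W$ be a $G(\N)$-space and let $\B\subset W$ be a $\sigma$-subalgebra. There is a system $(Y,\B)$, with the same probability algebra $\B$, such that
\begin{equation}\label{eq:stat}
\int_Y\prod_i w_if_i=\lim_{\alpha_{t_1}\to p}\cdots\lim_{\alpha_{t_n}\to p}\int_W\prod_i\sigma_\ba(w_i)f_i
\end{equation}
for all $J=\{t_1<\dots<t_n\}\subset\Z$, $w_i\in G(J)$ and $f_i\in L^\infty(\B)$.
\end{lemma}

\begin{proof}
Let $x$ be a random variable with values in $K=\{0,1\}^\N$ that generates $\B$. For an increasing family $\ba=(\alpha_t)_{t\in J}$ of blocks in $\N$, the law of $(\sigma_\ba(w)x)_{w\in G(J)}$ is a $G(J)$-invariant measure on $K^{G(J)}$. Let $\nu_J$ be the weak$^*$ limit of these laws, iterated as in \eqref{eq:stat}. Families that are not increasing do not affect this limit.

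Let $\bb=(\beta_t)_{t\in J'}$ be an increasing family of blocks contained in $J$. Then $\sigma_\ba\circ\sigma_\bb=\sigma_{\ba'}$, where $\alpha'_t=\bigcup_{s\in\beta_t}\alpha_s$. Repeated use of \eqref{eq:idem} shows that $y\mapsto y\circ\sigma_\bb$ maps $\nu_J$ to $\nu_{J'}$. The case $\beta_t=\{t\}$ shows that the $\nu_J$ are consistent, so they define a $G$-invariant measure on $Y=K^G$. The general case gives stationarity for the algebra generated by the coordinate at the identity, which we identify with $\B$.

Formula \eqref{eq:stat} holds by construction when the $f_i$ are continuous functions of $x$. It extends to bounded measurable functions by approximation, since every coordinate has the same law as $x$ in all the measures involved.
\end{proof}

We will use two consequences of \eqref{eq:stat}. An element of $\B$ that is $G_e(\N)$-invariant in $W$ belongs to $\B_e$ in $Y$. Also, if an integral on the right of \eqref{eq:stat} does not depend on $\ba$, then it keeps its value in $Y$.

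\subsection{Satedness}
A system $(X,\A)$ is \emph{sated} if
\[
\E(f\mid\CC_e(\B))=\E(f\mid\CC_e(\A))
\]
for every enlargement $(Y,\B)$, every nonempty $e\subset[0,d]$ and every $f\in L^2(\A)$. The next proof is Austin's energy increment argument \cite[Section 3]{A16}.

\begin{lemma}\label{lem:sated}
Every system has a sated enlargement.
\end{lemma}

\begin{proof}
The energy $\|\E(f\mid\CC_e(\A))\|_2$ is at most $\|f\|_2$, and it cannot decrease under enlargement. We construct successive enlargements $(X_n,\A^n)$ of the given system, together with countable dense sets $D_n\subset L^2(\A^n)$. At step $n$ we treat one pair $(f,e)$ with $f\in D_1\cup\dots\cup D_n$. We choose $(X_{n+1},\A^{n+1})$ so that the energy of this pair is within $1/n$ of its supremum over all enlargements of $(X_n,\A^n)$. We arrange that every pair is treated infinitely often.

The $G$-spaces generated by the $\A^n$ form an increasing chain. The completion of their union, with $\A^\infty=\bigvee_n\A^n$, is a system that enlarges every $(X_n,\A^n)$. No enlargement $(Y,\B)$ of it increases the energy of a pair $(f,e)$ with $f\in\bigcup_nD_n$. Since $\CC_e(\A^\infty)\subset\CC_e(\B)$, the two conditional expectations of such an $f$ are equal. These $f$ are dense in $L^2(\A^\infty)$.
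\end{proof}

\section{An IP Szemer\'edi theorem for arbitrary groups, and two applications}\label{sec:proof}

\subsection{Characteristic $\sigma$-algebras and multiple correlations}
The heart of the paper is the following proposition. In it and below, the condition $k\notin e$ means $k\in[0,d]\setminus e$.

\begin{proposition}\label{prop:key}
Let $(X,\A)$ be a $d$-system and let $e\subset[0,d]$ be nonempty. Suppose that $f\in L^\infty(\A_e)$ and $f_k\in L^\infty(\A)$, $k\notin e$, satisfy
\begin{equation}\label{eq:hyp}
\int f^{[e]}\prod_{k\notin e}f_k^{[k]}\neq0 .
\end{equation}
Then there are an enlargement $(Y,\B)$ and functions $u_k\in L^\infty(\B_{e\cup\{k\}})$, $k\notin e$, such that $\int f\prod_{k\notin e}u_k\neq0$.
\end{proposition}

Let $P(d,e)$ denote this statement, for given $d$ and $e$ and for all systems. We prepare its proof with three lemmas.

\begin{lemma}\label{lem:RI}
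Assume $P(d,e)$, and let $(X,\A)$ be a sated $d$-system. Then for all $f\in L^\infty(\A_e)$ and $f_k\in L^\infty(\A)$,
\begin{equation}\label{eq:RI}
\int f^{[e]}\prod_{k\notin e}f_k^{[k]}=\int\E(f\mid\CC_e(\A))^{[e]}\prod_{k\notin e}f_k^{[k]} .
\end{equation}
\end{lemma}

\begin{proof}
The function $f-\E(f\mid\CC_e(\A))$ lies in $L^\infty(\A_e)$. By satedness it is orthogonal to $L^2(\CC_e(\B))$ in every enlargement $(Y,\B)$. By $P(d,e)$, it cannot satisfy \eqref{eq:hyp}.
\end{proof}

\begin{lemma}[Omitting a position]\label{lem:omit}
Let $d\geq1$, and assume $P(d-1,a)$ for all $a$. Let $(X,\A)$ be a $d$-system, and let $\emptyset\neq e\subset S\subset[0,d]$ with $|S|=d$. Suppose that $f\in L^\infty(\A_e)$ and $f_k\in L^\infty(\A)$ satisfy
\[
\int f^{[e]}\prod_{k\in S\setminus e}f_k^{[k]}\neq0 .
\]
Then there are an enlargement $(Y,\B)$ and functions $u_k\in L^\infty(\B_{e\cup\{k\}})$, $k\in S\setminus e$, such that $\int f\prod_{k\in S\setminus e}u_k\neq0$.
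\end{lemma}

\begin{proof}
Through \eqref{eq:iso}, the action of $G_S$ makes $(X,\A)$ a $(d-1)$-system. Applying $\tau_{\min S}(1)^{-1}$ to the integrand turns our hypothesis into \eqref{eq:hyp} for that system. We obtain a $G_S$-space $Y'$ and bounded $G_{e\cup\{k\}}$-invariant functions $u_k$ on it, with $\int f\prod_ku_k\neq0$. Both $X$ and $Y'$ contain the $G_S$-space generated by $\A$. Let $Z$ be their relatively independent product over it.

By Theorem \ref{thm:coind}, there is a $G$-extension $W$ of $X$ that contains $Z$ as a $G_S$-space. Apply Lemma \ref{lem:stat} to $W$ and to the algebra $\B$ generated by $\A$ and the $u_k$. The resulting system enlarges $(X,\A)$, because $(X,\A)$ is already stationary. Each $u_k$ remains $G_{e\cup\{k\}}$-invariant in it, and $\int f\prod_ku_k$ is unchanged.
\end{proof}

The third lemma is the main construction.

\begin{lemma}[Doubling]\label{lem:double}
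Let $d\geq1$, put $j=d-1$, and let $(X,\A)$ be a $d$-system. There are an enlargement $(Y,\B)$ and integral-preserving unital algebra homomorphisms $\pi_0,\dots,\pi_j:L^\infty(\A)\to L^\infty(\B)$ with the following properties.
\begin{itemize}
\item[(i)] For all $f_0,\dots,f_d\in L^\infty(\A)$,
\[
\Big(\int\prod_{l=0}^df_l^{[l]}\Big)^2\leq\|f_d\|_2^2\int\prod_{l=0}^{j}(f_l\cdot\pi_lf_l)^{[l]} .
\]
\item[(ii)] $\pi_j$ maps $L^\infty(\A)$ into $L^\infty(\B_{\{j,d\}})$.
\item[(iii)] $\pi_j$ maps $L^\infty(\A_a)$ into $L^\infty(\B_a)$ for every nonempty $a\subset[0,j]$.
\item[(iv)] $\pi_jf=f$ for every $f\in L^\infty(\A_{\{j,d\}})$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $b(\alpha)=g_d(\alpha)$. Let $H=G_{[0,j]}(\N)$, and for $t\in\N$ let $H_t=G_{[0,j]}(\{t+1,t+2,\dots\})$. Then $b(s)$ commutes with $H_t$ for $s\leq t$, and $b(0)$ commutes with $H$. Moreover, $G(\N)$ is obtained from $H$ by adjoining generators $b(t)$, $t\in\N$, subject only to the relations that $b(t)$ commutes with $H_t$.

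Inside $X$, define
\[
\pi_lf=g_{ld}(0)^{-1}f\qquad(0\leq l\leq j),
\]
so that $\pi_j=b(0)^{-1}$. Let $\B$ be the $\sigma$-algebra generated by $\A$ and all the $\pi_l\A$. Let $\X_+$ be the $\sigma$-algebra generated by the $G(\N)$-translates of $\A$. Let $\D_t$ be the one generated by the $H_t$-translates of $\pi_j\A$. We will redefine $b(t)$ so that it is unchanged on $\X_+$ and acts trivially on $\D_t$.

\medskip\noindent\textbf{Claim.} \emph{For $t\in\N$, $F\in L^\infty(\X_+)$ and $\Psi\in L^\infty(\D_t)$ we have $\langle b(t)F,\Psi\rangle=\langle F,\Psi\rangle$.}

\medskip\noindent\emph{Proof of claim.}
By linearity and density, we may assume that $F$ is a finite product of $G(\N)$-translates of functions in $L^\infty(\A)$. Likewise we may assume that $\Psi=b(0)^{-1}\Psi_0$, where $\Psi_0$ is a finite product of $H_t$-translates of such functions. For blocks $\beta$ with $\max\beta\leq t$, put $v(\beta)=b(\beta)^{-1}\Psi_0$.

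All times in $\Psi_0$ exceed $t$, and all times in $F$ and $b(t)F$ are positive. Stationarity therefore gives a constant $\kappa$ such that
\begin{equation}\label{eq:v1}
\langle v(\beta'),v(\beta)\rangle=\kappa\qquad\text{whenever }\beta'<\beta ,
\end{equation}
and it also gives
\begin{equation}\label{eq:v2}
\langle F,v(s)\rangle=\langle F,\Psi\rangle,\qquad\langle b(t)F,v(s)\rangle=\langle b(t)F,\Psi\rangle\qquad(s\leq0).
\end{equation}
Put
\[
v_N=\frac1N\sum_{-N<s\leq0}v(s),\qquad v_N'=\frac1N\sum_{-2N<s\leq-N}v(s).
\]
By \eqref{eq:v1}, both $\|v_N\|_2^2$ and $\|v_N'\|_2^2$ tend to $\kappa$. For $s\leq 0$ we have $b(t)^{-1}v(s)=v(\{s,t\})$, so \eqref{eq:v1} also gives $\langle b(t)^{-1}v_N,v_N'\rangle=\kappa$. Hence $\|b(t)^{-1}v_N-v_N'\|_2\to0$. Now \eqref{eq:v2} yields
\[
\langle b(t)F,\Psi\rangle=\langle F,b(t)^{-1}v_N\rangle=\langle F,v_N'\rangle+o(1)=\langle F,\Psi\rangle+o(1),
\]
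which proves the claim.

\medskip
By the claim, the rule
\[
\phi_t\Big(\sum_iF_i\Psi_i\Big)=\sum_i(b(t)F_i)\Psi_i\qquad(F_i\in L^\infty(\X_+),\ \Psi_i\in L^\infty(\D_t))
\]
preserves integrals and $L^2$ norms. It is therefore well defined. It is multiplicative, and $b(t)\X_+=\X_+$, so it defines a measure-preserving automorphism $\phi_t$ of $\X_+\vee\D_t$. This automorphism commutes with $H_t$, because $H_t$ preserves $\X_+$ and $\D_t$ and commutes with $b(t)$.

Regard $X$ as an $H$-space. By Lemma \ref{lem:partial}, it has an $H$-extension $W$ on which every $\phi_t$ extends to an automorphism commuting with $H_t$. Letting $b(t)$ act by this automorphism makes $W$ a $G(\N)$-space. In $W$, the group $H$ acts on $X$ as before, the group $G(\N)$ acts on $\X_+$ as before, and every $b(t)$ with $t\in\N$ fixes $\pi_j\A$ pointwise.

Let $(Y,\B)$ be the system that Lemma \ref{lem:stat} produces from $W$ and $\B$. It enlarges $(X,\A)$, since the action on $\X_+$ has not changed. Property (ii) follows from the invariance of $\pi_j\A$ in $W$. Property (iii) holds because $b(0)$ commutes with $G_a(\N)\subset H$. Property (iv) is immediate from $\pi_j=b(0)^{-1}$.

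It remains to prove (i). We work in the original $G$-space $X$. Put $I=\int\prod_{l=0}^df_l^{[l]}$ and
\[
Q(\alpha)=\prod_{l=0}^jg_{ld}(\alpha)^{-1}f_l .
\]
Since $\tau_d(\alpha)g_{ld}(\alpha)^{-1}=\tau_l(\alpha)$, stationarity gives $\langle f_d,Q(\alpha)\rangle=I$ for every block $\alpha$. For $\beta<\alpha$ we have $g_{ld}(\beta\cup\alpha)^{-1}=g_{ld}(\alpha)^{-1}g_{ld}(\beta)^{-1}$, and hence
\[
\langle Q(\alpha),Q(\beta\cup\alpha)\rangle=\int\prod_{l=0}^j\tau_l(\alpha)\big(f_l\cdot g_{ld}(\beta)^{-1}f_l\big).
\]
By stationarity, the right-hand side is a constant $\kappa'$. Average $Q$ over the blocks $[-n,0]$ with $1\leq n\leq N$, apply the Cauchy--Schwarz inequality, and let $N\to\infty$. This gives $I^2\leq\|f_d\|_2^2\,\kappa'$.

Taking $\beta=\{0\}$, we see that
\[
\kappa'=\int\prod_{l=0}^j\tau_l(\alpha)(f_l\cdot\pi_lf_l)\qquad\text{for every block }\alpha\subset\N .
\]
Here every $\tau_l(\alpha)$ lies in $H$, so the same identity holds in $W$. By \eqref{eq:stat}, the integral on the right of (i) equals $\kappa'$.
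\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key}]
We use induction on $d$. For $d=0$ there is nothing to prove. Let $d\geq1$ and put $j=d-1$. By the induction hypothesis, Lemma \ref{lem:omit} is available. Note that an enlargement of an enlargement is an enlargement.

\medskip\noindent\emph{Case 1: $j\in e$ and $d\notin e$.}
Apply Lemma \ref{lem:double}, and put $f_j=f$ and $f_l=1$ for $l\in e\setminus\{j\}$. By (iii), $f\cdot\pi_jf\in L^\infty(\B_e)$. By (i) and \eqref{eq:hyp},
\[
\int(f\cdot\pi_jf)^{[e]}\prod_{k\in[0,j]\setminus e}(f_k\cdot\pi_kf_k)^{[k]}\neq0 .
\]
Lemma \ref{lem:omit} with $S=[0,j]$ gives, in a further enlargement, $G_{e\cup\{k\}}$-invariant functions $u_k$ with
\[
\int f\cdot\pi_jf\prod_{k\in[0,j]\setminus e}u_k\neq0 .
\]
By (ii), (iii) and \eqref{eq:meet}, the function $u_d:=\pi_jf$ is $G_{e\cup\{d\}}$-invariant. This proves $P(d,e)$.

\medskip\noindent\emph{Case 2: $j\in e$ and $d\in e$.}
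Put $e'=e\setminus\{d\}$. Apply Lemma \ref{lem:omit} to $e'$ and $S=[0,j]$. In an enlargement we obtain $G_{e'\cup\{k\}}$-invariant functions $u_k'$, $k\notin e$, with $\int f\prod_ku_k'\neq0$. Apply Lemma \ref{lem:double} to this enlargement, and put $u_k=\pi_ju_k'$. By (ii), (iii) and \eqref{eq:meet}, $u_k$ is $G_{e\cup\{k\}}$-invariant. By (iv),
\[
\int f\prod_ku_k=\int\pi_j\Big(f\prod_ku_k'\Big)=\int f\prod_ku_k'\neq0 .
\]

\medskip\noindent\emph{Case 3: $j\notin e$.}
By Lemma \ref{lem:sated} we may assume that $(X,\A)$ is sated. By Cases 1 and 2 and Lemma \ref{lem:RI}, the identity \eqref{eq:RI} then holds for every set of positions that contains $j$.

List the sets $a$ with $j\in a\subset e\cup\{j\}$ in order of nondecreasing size, as $a_1=\{j\},\dots,a_n=e\cup\{j\}$. We show by induction on $i\in[1,n]$ that there are $v_h\in L^\infty(\A_{a_h})$, for $i\leq h\leq n$, and $f_k'\in L^\infty(\A)$, for $k\notin e\cup\{j\}$, such that
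\begin{equation}\label{eq:peel}
\int f^{[e]}\prod_{h=i}^nv_h^{[a_h]}\prod_{k\notin e\cup\{j\}}(f_k')^{[k]}\neq0 .
\end{equation}
For $i=1$ this is \eqref{eq:hyp}, with $v_1=f_j$ and $v_h=1$ for $h>1$.

Suppose that \eqref{eq:peel} holds for some $i<n$, and put $a=a_i$. Then $e\not\subset a$, and $a_h\not\subset a$ for $h>i$. So every factor in \eqref{eq:peel} other than $v_i^{[a]}$ has the form $F^{[k]}$, with $F\in L^\infty(\A)$ and $k\notin a$. By \eqref{eq:RI} for the set $a$, we may replace $v_i$ by $\E(v_i\mid\CC_a(\A))$.

The products $\prod_{k\notin a}z_k$ with $z_k\in L^\infty(\A_{a\cup\{k\}})$ span a dense subspace of $L^2(\CC_a(\A))$. We may therefore replace $v_i$ by one such product and keep the integral nonzero. Note that $z_k^{[a]}=z_k^{[a\cup\{k\}]}=z_k^{[k]}$. If $k\in e\setminus a$, then $a\cup\{k\}=a_h$ for some $h>i$, and we absorb $z_k$ into $v_h$. Otherwise $k\notin e\cup\{j\}$, and we absorb $z_k$ into $f_k'$. This gives \eqref{eq:peel} for $i+1$.

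For $i=n$, \eqref{eq:peel} reads
\[
\int(fv_n)^{[e]}\prod_{k\notin e\cup\{j\}}(f_k')^{[k]}\neq0,
\]
where $fv_n\in L^\infty(\A_e)$. Lemma \ref{lem:omit} with $S=[0,d]\setminus\{j\}$ gives, in an enlargement, $G_{e\cup\{k\}}$-invariant functions $u_k$ with
\[
\int fv_n\prod_{k\notin e\cup\{j\}}u_k\neq0 .
\]
Taking $u_j=v_n$ completes the proof.
\end{proof}

\subsection{Multiple recurrence}

\begin{proposition}\label{prop:rec}
Let $d\geq1$, let $(X,\A)$ be a $d$-system, and let $E\in\A$ satisfy $\mu(E)\geq\ep$. Then
\[
\mu\Big(\bigwedge_{l=0}^d\tau_l(1)E\Big)\geq\frac\ep2\,\Delta_d(\ep/2).
\]
\end{proposition}

\begin{proof}
By Lemma \ref{lem:sated} we may assume that the system is sated. Then \eqref{eq:RI} holds for every $e$. Throughout the proof, $e$ and $a$ denote nonempty subsets of $[0,d]$.

Choose a $[0,1]$-valued random variable $x_e$ that generates $\A_e$. The tuple $x_{>e}=(x_a)_{a\supsetneq e}$ generates $\CC_e(\A)$. Let $F_e(\cdot\mid x_{>e})$ be the conditional distribution function of $x_e$ given $x_{>e}$. Adjoin independent uniform variables $\omega_e\in[0,1]$ that are independent of $X$, and put
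\begin{equation}\label{eq:xi}
\xi_e=(1-\omega_e)F_e(x_e-\mid x_{>e})+\omega_eF_e(x_e\mid x_{>e}).
\end{equation}
This is the usual randomized quantile transform. The variable $\xi_e$ is uniform conditionally on $x_{>e}$, and almost surely $x_e=\inf\{z:F_e(z\mid x_{>e})\geq\xi_e\}$. By downward induction on $|e|$, the variable $x_e$ is almost surely a Borel function of $(\xi_a)_{a\supset e}$. Write $\xi^{(l)}=(\xi_e)_{e\ni l}$. Since $x_{\{l\}}$ generates $\A$, there are Borel sets $E_l$ such that
\begin{equation}\label{eq:El}
1_E=1_{E_l}(\xi^{(l)})\quad\text{almost surely, for every }l\in[0,d].
\end{equation}

Now put $\hat x_e=x_e^{[e]}$, and define $\hat\xi_e$ by \eqref{eq:xi} with $\hat x$ in place of $x$. For each $l$, the family $(\hat x_e)_{e\ni l}$ is the image of $(x_e)_{e\ni l}$ under $\tau_l(1)$. Hence $(\tau_l(1)1_E,\hat\xi^{(l)})$ has the same law as $(1_E,\xi^{(l)})$. In particular,
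\begin{equation}\label{eq:Elhat}
\tau_l(1)1_E=1_{E_l}(\hat\xi^{(l)})\quad\text{almost surely}.
\end{equation}

We claim that the $\hat\xi_e$ are independent and uniform. If $a\not\subset e$, then every bounded function of $\hat x_a$ has the form $f_k^{[k]}$ for some $k\notin e$. So \eqref{eq:RI} shows that the conditional distribution function of $\hat x_e$ given $(\hat x_a)_{a\not\subset e}$ is $F_e(\cdot\mid\hat x_{>e})$. Consequently $\hat\xi_e$ is uniform and independent of $(\hat x_a,\omega_a)_{a\not\subset e}$. The latter family determines $(\hat\xi_a)_{a\not\subset e}$. Listing the sets $e$ in order of nonincreasing size proves the claim. It follows also that each $\xi^{(l)}$ is uniformly distributed on its cube.

Finally, we condition on the coordinate indexed by $[0,d]$, which occurs in every $\xi^{(l)}$. For $y\in[0,1]$ put
\begin{align*}
q(y)&=\Prob\big(\xi^{(l)}\in E_l\text{ for all }l\ \big|\ \xi_{[0,d]}=y\big),\\
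\hat q(y)&=\Prob\big(\hat\xi^{(l)}\in E_l\text{ for all }l\ \big|\ \hat\xi_{[0,d]}=y\big).
\end{align*}
For almost every $y$, Lemma \ref{lem:coupling} applies to the conditional law of the remaining coordinates of $\xi$ and to the sections of the $E_l$ at $y$. It shows that $\hat q(y)\geq\Delta_d(\ep/2)$ whenever $q(y)>\ep/2$. By \eqref{eq:El} we have $\int_0^1q\geq\ep$, so $q>\ep/2$ on a set of measure at least $\ep/2$. By \eqref{eq:Elhat}, the measure that we want to bound is $\int_0^1\hat q$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:partial} and \ref{thm:main}]
Suppose that Theorem \ref{thm:partial} fails for some $d$ and $\ep$. For each $r$, choose a counterexample, with set $E_r$. Let $g_m(t)$ act as $U_m(t)$ for $1\leq t\leq r$, and trivially for $t>r$. This defines an action of $G(\N)$.

The law $\nu_r$ of $(w1_{E_r})_{w\in G(\N)}$ is an invariant measure on the compact metrizable space $\{0,1\}^{G(\N)}$. Let $W$ be the $G(\N)$-space given by a weak$^*$ subsequential limit of the $\nu_r$. Let $E$ be the event that the coordinate at the identity equals $1$. Then $\mu(E)\geq\ep$, and
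\[
\mu\Big(\bigwedge_{l=0}^d\tau_l(\alpha)E\Big)\leq\delta\qquad\text{for every block }\alpha\subset\N .
\]
Apply Lemma \ref{lem:stat} to the algebra generated by $E$. In the resulting system we have $\mu(E)\geq\ep$ and $\mu(\bigwedge_l\tau_l(1)E)\leq\delta$. By \eqref{eq:delta}, this contradicts Proposition \ref{prop:rec}.

Theorem \ref{thm:main} follows on taking $U_m(t)=T_m^{\gamma_t}$, since then $U_m(\alpha)=T_m^{\gamma_\alpha}$.
\end{proof}

\subsection{Corners in $\Gamma^d$ and topological recurrence}

\begin{proof}[Proof of Corollary \ref{cor:corners}]
Let $T_i^\gamma$ act on subsets of $\Gamma^d$ by left multiplication by $\gamma$ in the $i$th coordinate. These actions commute and preserve $\mathfrak m$. The mean defines an invariant Radon probability measure on the Stone--\v Cech compactification of $\Gamma^d$, whose clopen sets correspond to the subsets of $\Gamma^d$. Let $E$ be the class of $\Lambda$ in the associated probability algebra. Then $\mu(E)\geq\ep$ and $\mathfrak m(1_{\Lambda_\gamma})=c_E(\gamma^{-1})$. The result follows from Theorem \ref{thm:main}, because the $\IP^*_r$ property is preserved by inversion.
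\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:top}]
The amenable group $\Gamma^d$ preserves a Radon probability measure $\mu$. By minimality and compactness, some finite number $n$ of translates of $V$ cover the space. Hence $\mu(V)\geq1/n$, and Theorem \ref{thm:main} applies with $r=r(d,1/n)$.
\end{proof}

\section{Uniform syndeticity and uniform lower bounds}\label{sec:uniform}

\begin{proof}[Proof of Corollary \ref{cor:synd}]
Let $R$ be any $\IP_r^*$ set, and suppose that no $2^{r-1}$ left translates of $R$ cover $\Gamma$. We choose $\gamma_1,\dots,\gamma_r$ recursively. Given $\gamma_1,\dots,\gamma_{t-1}$, let $F_t$ consist of the identity and the products $\gamma_\alpha$ with $\alpha\subset[1,t-1]$. Since $|F_t|\leq2^{r-1}$, we can choose $\gamma_t\notin F_t^{-1}R$. Then no $\gamma_\alpha$ lies in $R$, which is a contradiction. For right translates, apply the same argument to $R^{-1}$.
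\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:folner}]
Let $L$ be the limit inferior, let $\eta>0$, and put $r=r(d,\ep)$. Choose members $\Phi^1,\dots,\Phi^r$ of the net successively, subject to two conditions. The average of $c_E$ over $\Phi^t$ is at most $L+\eta$. Also $|\gamma\Phi^t\triangle\Phi^t|\leq\eta|\Phi^t|$ whenever $\gamma$ is a product of fewer than $r$ elements of $\Phi^1\cup\dots\cup\Phi^{t-1}$.

Let $\Omega=\Phi^1\times\dots\times\Phi^r$. Give $X^\Omega$ the average of the measures on its components. Let $U_m(t)$ act on the component indexed by $(\gamma_1,\dots,\gamma_r)$ as $T_m^{\gamma_t}$. Apply Theorem \ref{thm:partial} to the element of $X^\Omega$ that equals $E$ in every component. We obtain $\alpha$ such that
\[
\frac1{|\Omega|}\sum_{(\gamma_1,\dots,\gamma_r)\in\Omega}c_E(\gamma_\alpha)>\delta .
\]
Averaging first over $\gamma_{\max\alpha}$ shows that the left-hand side is at most $L+2\eta$. Since $\eta$ was arbitrary, $L\geq\delta$.
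\end{proof}

\appendix

\section{Extensions of group actions}\label{app:ext}

Suppose that two $H$-spaces contain a common invariant $\sigma$-subalgebra. Their relatively independent product over it is an $H$-space that extends both, and in which the two copies of the subalgebra are identified. We also use the following co-induction theorem of Austin, which involves no amenability hypothesis.

\begin{theorem}[{\cite[Theorem 2.1]{A16}}]\label{thm:coind}
Let $H'\leq H$ be countable groups. Let $X$ be an $H$-space, and let $Z$ be an extension of $X$ as an $H'$-space. Then there are an $H$-extension $W$ of $X$ and an $H'$-equivariant measure-preserving embedding $Z\to W$ that is the identity on $X$.
\end{theorem}

\begin{lemma}\label{lem:partial}
Let $H$ be a countable group and let $Z$ be an $H$-space. For each $t\in\N$, let $H_t\leq H$, and let $\phi_t$ be an $H_t$-equivariant measure-preserving isomorphism between two $H_t$-invariant $\sigma$-subalgebras of $Z$. Then $Z$ has an $H$-extension $W$ such that every $\phi_t$ extends to a measure-preserving automorphism of $W$ that commutes with $H_t$.
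\end{lemma}

\begin{proof}
Fix $t$. Form the relatively independent product of two copies of the $H_t$-space $Z$, identifying each element $D$ of the domain of $\phi_t$ in the second copy with $\phi_t(D)$ in the first. By Theorem \ref{thm:coind}, this product embeds in an $H$-extension $Z'$ of the first copy. The second copy then gives an $H_t$-equivariant embedding $Z\to Z'$ that extends $\phi_t$.

Thus, after extending the space, we can extend $\phi_t$ so that its domain contains $Z$. Applying this to $\phi_t^{-1}$, we can instead make its range contain $Z$. Iterate these steps, performing each of the two infinitely often for every $t$. Let $W$ be the completion of the union of the resulting chain of $H$-spaces. Each $\phi_t$ is then defined on a dense subalgebra of $W$ and has dense range. It therefore extends to an automorphism of $W$, and this automorphism commutes with $H_t$.
\end{proof}

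\section{A removal lemma for couplings}\label{app:removal}

A \emph{hypergraph} on $V=[1,N]$ will mean a family of sets $\mathcal H_l\subset V^{[0,d]\setminus\{l\}}$, for $l\in[0,d]$. Their elements are called \emph{edges}. A point $v\in V^{[0,d]}$ is a \emph{simplex} if $(v_k)_{k\neq l}\in\mathcal H_l$ for every $l$. The following is the hypergraph removal lemma of Gowers \cite{Gow} and of Nagle, R\"odl, Schacht and Skokan \cite{NRS,RS}; see also \cite{T06}.

\begin{theorem}\label{thm:removal}
For every $d\geq1$ and $\eta>0$ there is $\Delta_d(\eta)>0$ such that the following holds for all $N$. If a hypergraph on $[1,N]$ has at most $\Delta_d(\eta)N^{d+1}$ simplices, then all of its simplices can be destroyed by deleting at most $\eta N^d$ edges.
\end{theorem}

Let $\mathcal E$ be the family of nonempty proper subsets of $[0,d]$. For $x\in[0,1]^{\mathcal E}$, write $x^{(l)}=(x_e)_{l\in e\in\mathcal E}$.

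\begin{lemma}\label{lem:coupling}
Let $\xi$ be a random point of $[0,1]^{\mathcal E}$ such that each $\xi^{(l)}$ is uniformly distributed on its cube. Let $E_0,\dots,E_d$ be Borel subsets of these cubes, and put
\[
\Sigma=\{x\in[0,1]^{\mathcal E}:x^{(l)}\in E_l\text{ for all }l\}.
\]
If $\Prob(\xi\in\Sigma)>\eta$, then $\Sigma$ has Lebesgue measure at least $\Delta_d(\eta)$.
\end{lemma}

\begin{proof}
Changing one $E_l$ on a set of measure $\zeta$ changes both $\Prob(\xi\in\Sigma)$ and the measure of $\Sigma$ by at most $\zeta$. We may therefore assume that the $E_l$ are unions of cells of a grid, and replace $[0,1]$ by a finite set $K$ with the uniform measure. Put
\[
\rho(x)=|K|^{|\mathcal E|}\,\Prob(\xi=x)\,1_\Sigma(x).
\]
For uniform $x\in K^{\mathcal E}$ we have $\E\rho(x)>\eta$, and $\E(\rho(x)\mid x^{(l)})\leq1$ for every $l$.

Let $V=[1,N]$. For each $e\in\mathcal E$ and each tuple in $V^{[0,d]\setminus e}$, choose an independent uniform label in $K$. For $v\in V^{[0,d]}$, let $x(v)_e$ be the label of $(v_k)_{k\notin e}$. Then $x(v)$ is uniform in $K^{\mathcal E}$, and $x(v)^{(l)}$ does not depend on $v_l$. Declare $(v_k)_{k\neq l}$ to be an edge if $x(v)^{(l)}\in E_l$. Thus $v$ is a simplex exactly when $x(v)\in\Sigma$.

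If $v$ and $v'$ differ in every coordinate, then $x(v)$ and $x(v')$ are independent. Hence, as $N\to\infty$, the density of simplices tends in probability to the measure of $\Sigma$, and the average of $\rho(x(v))$ over $v$ tends in probability to $\E\rho$.

Give each tuple $(v_k)_{k\neq l}$ the weight $\lambda=N^{-1}\sum_{v_l}\rho(x(v))$. Conditionally on $x(v)^{(l)}$, the summands are independent and bounded, and have mean at most $1$. Hence $\E(\lambda-1)_+=O(N^{-1/2})$. We can therefore choose the labels, for each $N$, so that both limits above hold and so that the sum of $(\lambda-1)_+$ over all such tuples is $o(N^d)$.

Let $D$ be a set of edges that meets every simplex. Since $\rho$ vanishes outside $\Sigma$,
\[
\E\rho-o(1)\leq\frac1{N^{d+1}}\sum_v\rho(x(v))\leq\frac1{N^d}\sum_{\text{edges in }D}\lambda\leq\frac{|D|}{N^d}+o(1).
\]
So $|D|>\eta N^d$ once $N$ is large. By Theorem \ref{thm:removal}, the density of simplices then exceeds $\Delta_d(\eta)$. Letting $N\to\infty$ proves the lemma.
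\end{proof}

\end{document}
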